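\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Area}{\mathrm{Area}}
\newcommand{\Ind}{\mathrm{Index}}
\newcommand{\Diam}{\mathrm{Diameter}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\wh}{\widehat}
\newcommand{\ve}{\varepsilon}

\begin{document}
\title{Geometry of embedded anisotropic CMC surfaces\\ of finite index}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given a closed Riemannian $3$-manifold $X$ and a smooth even elliptic integrand $\Phi$ on $X$, let $M\subset X$ be a closed connected embedded surface of constant $\Phi$-mean curvature $H$. We do not assume that $\Phi$ is close to the area integrand, nor any bound on the mass ratios of $M$. From a structure theorem for such surfaces (Theorem~\ref{structure} below) we deduce the following, where $g(M)$ is the genus and $C,H_0$ depend only on $X$ and $\Phi$:
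\begin{enumerate}
\item $g(M)+1\leq C\,(\Ind(M)+\Area(M))$.
\item The area of $M$ in any ambient ball of radius $r$ is at most $C\,(\Ind(M)+\Area(M))\,r^2$. Moreover, embedded $\Phi$-minimal surfaces of bounded area and index satisfy a compactness theorem.
\item If $|H|\geq H_0$, then each of $H^2\Area(M)$, $|H|\,\Diam(M)$ and $g(M)+1$ is at most $C\,\Ind(M)$.
\end{enumerate}
\end{abstract}

\section{Introduction}

In what follows, $X$ is a closed Riemannian $3$-manifold and $\Phi$ is an \emph{even elliptic integrand} on $X$. This means that $\Phi(x,v)$ is smooth and positive for $v\in T_xX\setminus\{0\}$, that $\Phi(x,tv)=|t|\,\Phi(x,v)$ for $t\neq0$, and that the Hessian $\Psi$ of $\Phi$ in $v$ is positive definite on $v^\perp$. The energy of a surface $M\subset X$ with unit normal $N$ is $\int_M\Phi(x,N)$. Its first variation in the direction $fN$ is $\int_MH_\Phi f$, where
\begin{equation}\label{HPhi}
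H_\Phi=\tr(\Psi A_M)+b(x,N).
\end{equation}
Here $A_M=\nabla N$, $\Psi$ is evaluated at $(x,N)$, and $b$ is a smooth function which is odd in $N$. We call $M$ a \emph{$(\Phi,H)$-surface} if $H_\Phi$ equals a constant $H$, and \emph{$\Phi$-minimal} if $H=0$. In the latter case $M$ may be one-sided.

The Jacobi operator $L$ of a $(\Phi,H)$-surface is the derivative of $-H_\Phi$ under normal variations. It is self-adjoint, since $M$ is critical for the energy minus $H$ times the volume. Computing $q=L1$ on parallel surfaces with the Riccati equation, one finds
\begin{equation}\label{Jacobi}
L=\operatorname{div}(\Psi\nabla\,\cdot\,)+q,\qquad |q-\tr(\Psi A_M^2)|\leq C(|A_M|+1).
\end{equation}
The operator $L$ does not depend on the local choice of $N$. The index of $M$ is the number of negative directions of
\[
Q(\varphi)=\int_M\langle\Psi\nabla\varphi,\nabla\varphi\rangle-q\varphi^2
\]
on sections $\varphi N$ of the normal bundle.

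For the area integrand, bounds on area and index control the topology and give compactness. The aim of this article is to decide whether this remains true for an arbitrary $\Phi$. Two basic tools are missing in that generality: the monotonicity formula, which characterizes the area integrand~\cite{Al}, and an area-independent curvature estimate for stable surfaces. We show that for embedded surfaces the answer is affirmative, with linear bounds. If $M$ is non-orientable, $g(M)$ stands for the genus of its orientable cover.

\begin{theorem}[Curvature, genus and area estimates]\label{main}
There exist $C,H_0>0$, depending only on $X$ and $\Phi$, such that the following hold for every $H\in\R$ and every closed connected embedded $(\Phi,H)$-surface $M\subset X$.
\begin{enumerate}
\setcounter{enumi}{-1}
\item\label{It0} The total curvature of $M$ satisfies
\begin{equation}\label{maineq}
\int_M\big(|A_M|^2+H^2+1\big)\leq C\,\big(\Ind(M)+\Area(M)\big).
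\end{equation}
\item\label{It1} {\rm (Item 1 in the abstract).} $g(M)+1\leq C\,(\Ind(M)+\Area(M))$. In particular,
\[
\Area(M)\geq\frac{g(M)+1}{2C}\qquad\text{whenever}\quad g(M)+1\geq2C\,\Ind(M).
\]
\item\label{It2} {\rm (Item 2 in the abstract).} For all $p\in X$ and $r>0$,
\[
\Area(M\cap B_X(p,r))\leq C\,\big(\Ind(M)+\Area(M)\big)\,r^2.
\]
Furthermore, every sequence of closed connected embedded $\Phi$-minimal surfaces with bounded area and index has a subsequence converging to a closed embedded $\Phi$-minimal surface. The convergence is smooth, with finite multiplicity, outside a finite set.
\item\label{It3} {\rm (Item 3 in the abstract).} If $|H|\geq H_0$, then
\[
\Area(M)\leq\frac{C\,\Ind(M)}{H^2},\qquad \Diam(M)\leq\frac{C\,\Ind(M)}{|H|},\qquad g(M)+1\leq C\,\Ind(M),
\]
where the diameter is the intrinsic one.
\end{enumerate}
\end{theorem}

The linear dependence cannot be improved in general: minimal surfaces for the area integrand also satisfy $\Ind(M)\leq C(g(M)+\Area(M))$, see~\cite{EM}. The theorem makes no claim about immersed surfaces or about integrands which are not even.

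There is an extensive literature for the area integrand. Sharp~\cite{Sh} proved compactness under area and index bounds. Chodosh, Ketover and Maximo~\cite{CKM} described how surfaces of bounded index degenerate, and Song~\cite{So} bounded the topology linearly in the index for fixed area. Meeks and P\'erez~\cite{MP} bounded the genus of a CMC surface of fixed index linearly in its area, and Caniato~\cite{Ca} recently obtained genus estimates for minimal surfaces which are linear in the index and the area.

For general $\Phi$, White~\cite{W1} proved compactness under bounds on area and \emph{genus}. Stable surfaces are understood under quadratic area growth~\cite{W2} or when $\Phi$ is close to area~\cite{Lin}; see the discussion in~\cite{CL}. The closest work to ours is that of Jiao and Zou~\cite{JZ}, who prove compactness theorems for bounded index as part of a min-max scheme designed to preserve uniform mass-ratio bounds; see also~\cite{DD,DHW}. Item~\ref{It2} shows that such mass-ratio bounds follow from the area and the index. As far as we know, it was open for general $\Phi$ whether area and index bound the genus at all.

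Our plan comes from~\cite{MP}. There the curvature is confined to a controlled number of regions, the area of their collar neighborhoods is estimated through the total curvature, and disjoint unstable domains are counted against the index. In~\cite{MP} the first step rests on the curvature estimate for stable surfaces. We replace it by two consequences of embeddedness: the curvature decays exponentially away from the concentration regions, and closely stacked sheets are almost stable.

Several ingredients are classical. Lemma~\ref{epsreg} is the argument of Choi and Schoen~\cite{CS}, and Proposition~\ref{collar} uses the Fiala--Hartman comparison~\cite{Ha}. Viewing the separation between sheets as a positive Jacobi field is familiar from~\cite{CM,MPR}. Randomly shifted grids at many scales appear in~\cite{BS}.

\section{The Structure Theorem}

From now on, $C$ and $c$ are positive constants depending only on $X$ and $\Phi$, unless other dependence is displayed. They may change from line to line, and they never depend on $H$. We write $B_M(x,r)$ for intrinsic balls, $K$ for the Gauss curvature of $M$, and $K^-=\max\{-K,0\}$.

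\begin{definition}\label{defL}
Let $\Lambda$ be the space of closed connected embedded $(\Phi,H)$-surfaces in $X$, with $H$ arbitrary. If $M\in\Lambda$ is two-sided, we choose $N$ so that $H\leq0$. We set
\[
\kappa=1+|H|,\qquad V=\big(|A_M|^2+\kappa^2\big)^{1/2},\qquad d\mu=V^2\,dA,\qquad m=\mu(M).
\]
The \emph{gap function} of $M$ is
\[
w(x)=\inf\{t>0\mid\exp_x(tN)\in M\}\in(0,\infty],
\]
where both unit normals at $x$ are allowed if $M$ is one-sided.
\end{definition}

Since $M$ is compact and embedded, $w$ has a positive lower bound and is lower semicontinuous. By~\eqref{HPhi}, $|H|\leq C(|A_M|+1)$. Together with~\eqref{Jacobi} and the Gauss equation, this gives a constant $\delta=\delta(X,\Phi)>0$ such that
\begin{equation}\label{qbounds}
|K|+|q|\leq CV^2,\qquad q\geq\delta V^2-C.
\end{equation}

Given a positive $1$-Lipschitz function $\rho$ on $M$, we multiply the induced metric by $\rho^{-2}$ and denote by $\wh d$, $\wh B$ and $\wh A$ the resulting distance, balls and area measure. Note that $\log\rho$ is $1$-Lipschitz for $\wh d$. For $\gamma>0$ we define
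\[
T_\gamma=\{x\in M\mid w(x)\geq\gamma\rho(x)\},\qquad T_\gamma^1=\{x\in M\mid\wh d(x,T_\gamma)\leq1\}.
\]

\begin{theorem}[Structure Theorem for embedded $(\Phi,H)$-surfaces]\label{structure}
For every $M\in\Lambda$ we have $m\geq c$. Moreover, there exist a positive $1$-Lipschitz function $\rho$ on $M$ and a non-empty finite set $Y\subset M$ with the following properties.
\begin{enumerate}
\item\label{S1} \underline{Bounded curvature at scale $\rho$:} $\rho V\leq1$ on $M$.
\item\label{S2} \underline{Concentration of curvature:} $\#Y\leq Cm$, and $\rho V\leq C\exp\big(-\tfrac12\wh d(\cdot,Y)\big)$ on $M$.
\item\label{S3} \underline{Area of collar neighborhoods:} $\wh A\big(\{\wh d(\cdot,Y)\leq t\}\big)\leq Cm\,t^2$ for all $t>0$.
\item\label{S4} \underline{Region with close sheets:} For every $\ve>0$ there is $\gamma>0$, independent of $M$, such that every Lipschitz function $\varphi$ on $M$ satisfies
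\[
Q(\varphi)\geq-\ve\int_M\varphi^2\,d\wh A-C\int_{T^1_\gamma}\varphi^2\,d\wh A.
\]
\end{enumerate}
\end{theorem}

The index plays no role in this statement. The rest of the section is devoted to its proof.

\subsection{Proof of item~\ref{S1} of Theorem~\ref{structure}}\label{secscale}

A bound on $A_M$ makes $M$ locally a $C^{1,1}$ graph, and $H_\Phi=H$ is then a uniformly elliptic quasilinear equation. Schauder estimates therefore give the following standard fact.
\begin{itemize}
\item[(G)] If $V\leq1/s$ on $B_M(x,s)$, then, in normal coordinates of $X$ at $x$, the ball $B_M(x,cs)$ is a graph over a domain of $T_xM$ with gradient at most $1$. On this ball $s^{j+1}|\nabla^jA_M|\leq C$ for $j=0,1,2$.
\end{itemize}
The constants are independent of $H$, because $V\leq1/s$ forces $s\leq1$ and $s|H|\leq1$.

\begin{lemma}\label{epsreg}
For each $\omega\in(0,1)$ there is $\ve_0=\ve_0(\omega)>0$ such that $\mu(B_M(x,r))\leq\ve_0$ implies $rV(x)\leq\omega$.
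\end{lemma}
\begin{proof}
Suppose $rV(x)>\omega$, and let $y$ maximize $(r-d_M(x,y))V(y)$. Put $s=\omega/(2V(y))$. Then $2s<r-d_M(x,y)$, so $B_M(y,s)\subset B_M(x,r)$ and $V\leq2V(y)\leq1/s$ on $B_M(y,s)$. By (G), $V\geq V(y)/2$ on a graphical ball of radius $c(\omega)/V(y)$ centered at $y$. Hence $\mu(B_M(x,r))\geq c(\omega)$.
\end{proof}

Let $\omega\in(0,1/3]$; its value will be fixed in Claim~\ref{peaks}. Letting $r\to\infty$ in the lemma shows that $m>\ve_0$. So for each $x\in M$ there is a unique $r(x)>0$ with $\mu(B_M(x,r(x)))=\ve_0$, and the function $r$ is $1$-Lipschitz.

Choose points $p_1,p_2,\ldots$ successively, writing $r_i=r(p_i)$, so that $p_i$ minimizes $r$ on the compact set
\[
\{x\in M\mid d_M(x,p_j)\geq r(x)+r_j\ \text{ for all }j<i\}.
\]
The balls $B_M(p_i,r_i)$ are disjoint, so this set becomes empty after $k\leq m/\ve_0$ steps. Define
\begin{equation}\label{defrho}
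\rho(x)=\min_{1\leq i\leq k}\big(d_M(x,p_i)+r_i\big).
\end{equation}
This function is $1$-Lipschitz, and $r\leq\rho$. Given $x$, let $i$ be the first index with $d_M(x,p_i)<r(x)+r_i$. Then $x$ was a competitor when $p_i$ was chosen, so $r_i\leq r(x)$ and $\rho(x)\leq3r(x)$. By Lemma~\ref{epsreg},
\begin{equation}\label{small}
E:=\rho V\leq3\omega\leq1.
\end{equation}
This proves item~\ref{S1}. Observe that $d\mu=E^2\,d\wh A$.

Since $\rho$ is $1$-Lipschitz, (G) applies at every $x$ with $s=\rho(x)/2$. Thus $\wh d$-balls of a fixed small radius are uniformly bi-Lipschitz to Euclidean disks, and $\wh d$-balls of radius $2$ have $\wh A$-measure at most $C$.

\subsection{Area growth of collar neighborhoods}

The constants in the next result do not depend on $\omega$.

\begin{proposition}\label{collar}
The distribution $\Delta\log\rho$ is a signed measure, and
\begin{equation}\label{TV}
|\Delta\log\rho|(M)\leq4\pi k+2\int_MK^-.
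\end{equation}
For every finite set $Z\subset M$ and every $t>0$,
\begin{equation}\label{growth}
\wh A\big(\{\wh d(\cdot,Z)\leq t\}\big)\leq C\,(\#Z+k+m)\,t^2.
\end{equation}
\end{proposition}
\begin{proof}
Up to a null set, $M$ is the disjoint union of the cells on which the minimum in~\eqref{defrho} is attained at a given index $i$. In geodesic polar coordinates $ds^2+J^2d\theta^2$ at $p_i$, the $i$-th cell has the form $\{s<s_i(\theta)\}$, and $\rho=s+r_i$ on it. Let $\psi\geq0$ be smooth. Integrating by parts along the rays and discarding the non-positive endpoint terms, we get
\[
-\int_M\langle\nabla\psi,\nabla\log\rho\rangle\leq\sum_i\int_0^{2\pi}\!\!\int_0^{s_i(\theta)}\psi\,\frac{F}{(s+r_i)^2}\,ds\,d\theta,\qquad F=(s+r_i)J_s-J.
\]
We have $F(0)=r_i$ and $F_s=-(s+r_i)KJ\leq(s+r_i)K^-J$. By Fubini's theorem,
\[
\int_0^{s_i(\theta)}\frac{F^+}{(s+r_i)^2}\,ds\leq1+\int_0^{s_i(\theta)}K^-J\,ds.
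\]
Hence $\Delta\log\rho$ is a measure whose positive part has mass at most $2\pi k+\int_MK^-$. Its total mass is zero, and~\eqref{TV} follows.

Next consider any smooth metric on $M$, with curvature $K_*$, and decompose $M$ into the Voronoi cells of $Z$. Along a ray of a cell, $J_{ss}\leq K_*^-J$. Thus $J\leq s\,(1+\int K_*^-J\,ds)$, the integral being taken over the whole ray inside the cell. So the $t$-neighborhood of $Z$ has area at most
\begin{equation}\label{FH}
\Big(\pi\,\#Z+\frac12\int_MK_*^-\,dA_*\Big)t^2.
\end{equation}
Apply this to the induced metric multiplied by $\rho_\tau^{-2}$, where $\log\rho_\tau$ is the solution at time $\tau$ of the heat equation with initial value $\log\rho$. Its curvature form is $(K+\Delta\log\rho_\tau)\,dA$, and $\int_M|\Delta\log\rho_\tau|\leq|\Delta\log\rho|(M)$. By~\eqref{TV} and~\eqref{qbounds}, $\int_MK_*^-\,dA_*\leq C(k+m)$. Since $\rho_\tau\to\rho$ uniformly as $\tau\to0$, \eqref{FH} gives~\eqref{growth}.
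\end{proof}

\subsection{Proof of items~\ref{S2} and~\ref{S3} of Theorem~\ref{structure}}

Call $y\in M$ a \emph{peak} if
\begin{equation}\label{peak}
E(z)\leq E(y)\exp\big(\tfrac12\wh d(y,z)\big)\qquad\text{for all }z\in M.
\end{equation}
Consider the measure $\sigma=|\Delta\log\rho|+\sum_i\delta_{p_i}$, which is invariant under rescaling of the metric. We show that every peak has a definite amount of $\sigma$ nearby.

\begin{claim}\label{peaks}
There exist $\omega\in(0,1/3]$ and $R_0>0$, depending only on $X$ and $\Phi$, such that for every $M\in\Lambda$ each peak $y$ satisfies $\sigma(\wh B(y,R_0))\geq1/R_0$.
\end{claim}
\begin{proof}
Otherwise there are surfaces $M_n\in\Lambda$, with functions $\rho_n$ built from $\omega=1/n$, and peaks $y_n$ such that $\sigma(\wh B(y_n,n))<1/n$. In particular, $\wh B(y_n,n)$ contains none of the points $p_i$. Put
\[
E_n=E(y_n),\qquad\lambda_n=\rho_n(y_n)\kappa_n,\qquad\text{so that}\quad\rho_n(y_n)\leq\lambda_n\leq E_n\leq3/n.
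\]
Work in normal coordinates at $y_n$ in which $T_{y_n}M_n$ is horizontal, and rescale distances by $1/\rho_n(y_n)$. We pass to subsequences freely.

\emph{Step 1: the limit covers a punctured plane.} By~\eqref{small} and (G), the rescaled surfaces converge smoothly, on sets at bounded $\wh d$-distance from $y_n$, to a connected flat surface $S$ with a local isometry $\Pi\colon S\to\R^2$. The rescaled functions $\rho_n$ converge locally uniformly to a positive $1$-Lipschitz function $\rho$ on $S$, and the metric $\rho^{-2}\Pi^*|dz|^2$ is complete.

The function $\log\rho$ is harmonic, hence smooth. By~\eqref{defrho}, each point of $M_n$ is the origin of a geodesic ending at some $p_i$, along which $\rho_n$ decreases at unit rate. The $p_i$ escape to infinity, so $|\nabla\rho|=1$ on $S$. These two facts give $\nabla^2\rho(\nabla\rho,\cdot)=0$ and $\Delta\rho=1/\rho$. Therefore the Hessian of $\rho^2/2$ is the metric of $S$, and after a translation of $\R^2$ we have $\rho=|\Pi|$. Thus $\Pi$ is a local isometry from a complete surface to $(\R^2\setminus\{0\},|z|^{-2}|dz|^2)$, and so it is a covering map.

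Let $\mathcal U$ be the universal cover of $\R^2\setminus\{0\}$, and let $z_0\in\mathcal U$ correspond to the base points, so $|z_0|=1$. Write $d_0$ for the distance to $z_0$ in the metric $|z|^{-2}|dz|^2$. On any compact subset of $\mathcal U$, for $n$ large, part of $M_n$ is parametrized as the graph of a function $u_n$, with $u_n(z_0)=0$ and $Du_n(z_0)=0$.

\emph{Step 2: linearization.} Fix $t>1$ and apply~\eqref{peak} at the point over $tz_0$. Since $\rho_n\kappa_n\leq E$, we get
\[
(t+o(1))\,\lambda_n\leq(t^{1/2}+o(1))\,E_n.
\]
As $t$ is arbitrary, $\lambda_n/E_n\to0$. Hence the rescaled second fundamental form has norm $(1+o(1))E_n$ at $y_n$.

In the rescaled coordinates, the constant $H_n$, the term $b$ and the Christoffel symbols of $X$ are all $O(\lambda_n)$. So the equation $H_\Phi=H_n$ reads
\[
\sum_{i,j}a_n^{ij}D_{ij}u_n=h_n.
\]
On compact sets, $\|h_n\|_{C^1}=O(\lambda_n)$, and the coefficients $a_n$ are bounded in $C^1$ and converge to a constant positive definite matrix $a$. By~\eqref{peak}, the functions $u_n/E_n$ are locally bounded in $C^2$. By Schauder estimates they converge in $C^2_{\rm loc}(\mathcal U)$ to a function $u$ with
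\begin{equation}\label{limit}
\sum_{i,j}a^{ij}D_{ij}u=0,\qquad|D^2u|(z_0)=1,\qquad|D^2u|\leq|z|^{-1}e^{d_0/2}.
\end{equation}

\emph{Step 3: embeddedness.} Let $\Theta$ generate the deck group of $\mathcal U$. Two local graphs in the embedded surface $M_n$ that share a point coincide near that point. So on a compact connected set, $u_n\circ\Theta-u_n$ is either identically zero or nowhere zero. Consequently $u\circ\Theta-u$ does not change sign.

After a linear change of the variable $z$, the function $u$ is harmonic, and $\mathcal U$ is conformally $\mathbb C$. By Liouville's theorem, $u\circ\Theta-u$ is constant. Hence $u_z$ is a single-valued holomorphic function on $\mathbb C\setminus\{0\}$. By~\eqref{limit}, its derivative $u_{zz}$ is $O(|z|^{-3/2})$ at $0$ and $O(|z|^{-1/2})$ at infinity. Thus $u_{zz}=\alpha/z$ for a constant $\alpha$, and $\alpha=0$ because $u_z$ is single-valued. This contradicts $|D^2u|(z_0)=1$.
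\end{proof}

Fix $\omega$ and $R_0$ as in the claim. Now $\ve_0$ is fixed as well, so $m\geq c$ and $k\leq Cm$. By~\eqref{TV}, $\sigma(M)\leq Cm$.

Given $x\in M$, let $y$ maximize $E(y)\exp(-\frac12\wh d(x,y))$. By the triangle inequality $y$ is a peak. Comparing with the competitor $x$ and using $E\leq1$, we obtain
\begin{equation}\label{decay}
E(x)\leq\exp\big(-\tfrac12\wh d(x,y)\big).
\end{equation}
Let $Y$ be a maximal set of peaks with mutual $\wh d$-distances at least $2R_0$. The balls $\wh B(y,R_0)$, $y\in Y$, are disjoint, so $\#Y\leq R_0\,\sigma(M)\leq Cm$. Every peak is within $\wh d$-distance $2R_0$ of $Y$, so~\eqref{decay} gives item~\ref{S2}. Item~\ref{S3} is~\eqref{growth} with $Z=Y$.

\subsection{Proof of item~\ref{S4} of Theorem~\ref{structure}}

A sheet of $M$ lying close to a point $x$ may be highly curved at the scale $\rho(x)$. For this reason we use it only as a barrier.

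Using a partition of unity in the charts given by (G), choose a smooth function $\tilde\rho$ with
\[
\rho\leq\tilde\rho\leq C\rho,\qquad|\nabla\tilde\rho|+\rho\,|\nabla^2\tilde\rho|\leq C.
\]
By (G) and~\eqref{qbounds}, there is $C_0=C_0(X,\Phi)>0$ such that $L\tilde\rho\leq C_0\,\tilde\rho/\rho^2$ on $M$. Let $\chi=\max\{0,1-\wh d(\cdot,T_\gamma)\}$, with $\chi=0$ if $T_\gamma$ is empty. Define
\[
\lambda=\inf\Big\{Q(\varphi)+C_0\int_M\chi\varphi^2\,d\wh A\ \Big|\ \int_M\varphi^2\,d\wh A=1\Big\},
\]
the infimum being over functions on $M$. It suffices to prove that $\lambda\geq-\ve$ when $\gamma$ is small.

Suppose that $\lambda<-\ve$. The first eigenfunction $f>0$ satisfies
\begin{equation}\label{eigen}
Lf=(C_0\chi-\lambda)\frac f{\rho^2}>(C_0\chi+\ve)\frac f{\rho^2}.
\end{equation}
Since $|q|\leq C/\rho^2$, we have $-C\leq\lambda<0$. Harnack's inequality and Schauder estimates at scale $\rho$ then give
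\begin{equation}\label{harnack}
\rho\,|\nabla f|+\rho^2|\nabla^2f|\leq Cf,
\end{equation}
with $C$ independent of $\gamma$ and $\ve$.

The function $W=\min\{w,\gamma\tilde\rho\}$ is positive and lower semicontinuous. Multiply $f$ by a constant so that $f\leq W$ on $M$, with equality at some point $x$. There are two cases.

\emph{Case 1: $w(x)\geq\gamma\tilde\rho(x)$.} Then $x\in T_\gamma$, so $\chi(x)=1$. Also $f$ touches $\gamma\tilde\rho$ from below at $x$. Hence $Lf\leq L(\gamma\tilde\rho)\leq C_0f/\rho^2$ at $x$, which contradicts~\eqref{eigen}.

\emph{Case 2: $w(x)<\gamma\tilde\rho(x)$.} Then $f(x)=w(x)$. If $M$ is one-sided, take near $x$ the normal $N$ which realizes $w(x)$. For $\gamma$ small, the normal exponential map is a diffeomorphism on a neighborhood of $(x,f(x))$. Let $G$ be the graph $\{\exp_{x'}(f(x')N)\}$ over a small neighborhood of $x$, oriented by continuity from $N$, and let $y\in G$ be the point over $x$.

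We have $y\in M$. Since $f\leq w$, no point of $M$ near $y$ lies strictly below $G$. So the sheet of $M$ through $y$ is tangent to $G$ and lies on the side to which the normal of $G$ points. Because $\Phi$ is even, the $\Phi$-mean curvature of this sheet with respect to that normal is $H$ or $-H$. In both cases it is at least $H$, as $H\leq0$. Since $\Psi$ is positive definite, comparison of the second fundamental forms at $y$ in~\eqref{HPhi} gives
\begin{equation}\label{compare}
H_\Phi(G)(y)\geq H.
\end{equation}

After rescaling by $1/\rho(x)$, the $\Phi$-mean curvature of a normal graph is a smooth function of the $2$-jet of the graphing function. By (G), its second derivatives are uniformly bounded near the zero jet. By~\eqref{harnack}, the rescaled $2$-jet of $f$ at $x$ has size at most $Cf/\rho\leq C\gamma$. Taylor's formula yields
\[
H_\Phi(G)(y)\leq H-Lf(x)+C\gamma\,\frac{f(x)}{\rho(x)^2}.
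\]
With~\eqref{compare}, this gives $Lf\leq C\gamma f/\rho^2$ at $x$, which contradicts~\eqref{eigen} once $C\gamma<\ve$. The proof of Theorem~\ref{structure} is complete.

\section{The proof of Theorem~\ref{main}}

Fix $M\in\Lambda$, and let $\rho$ and $Y$ be given by Theorem~\ref{structure}.

\subsection{Normalizing the ambient space}

Embed $X$ isometrically in some $\R^n$, with coordinates $x^1,\ldots,x^n$. The Riemannian and Euclidean distances on $X$ are comparable. Choose $\ell_0>0$ such that the intersection of $X$ with any cube of side $\ell_0$ lies in an open geodesic ball diffeomorphic to $\R^3$. The part of $M$ in such a ball is properly embedded in a simply connected manifold, so it is two-sided.

\subsection{A preliminary result on cutting $M$ into pieces}

We cut $M$ according to scale and position. A piece may contain arbitrarily many sheets, but only a bounded part of it lies in $T_\gamma^1$.

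\begin{proposition}\label{cut}
Given $D\geq2$ and a measurable set $\Omega\subset M$, there is a Lipschitz function $\xi\colon M\to[0,1]$ such that:
\begin{enumerate}
\item $\wh A(\Omega\cap\{\xi<1\})\leq C\wh A(\Omega)/D$.
\item $|\nabla\xi|\leq C(\rho^{-1}+D)$ almost everywhere.
\item The set $\{\xi>0\}$ is a finite disjoint union of two-sided open sets $P_j$, and $\wh A(P_j\cap T_\gamma^1)\leq C(D,\gamma)$ for all $j$ and all $\gamma\in(0,1)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Take $a\in[0,D]$ and $b_1,\ldots,b_n\in[0,1]$. For $i\in\Z$ put
\[
s_i=e^{a+iD},\qquad\ell_i=\min\{Ds_{i+1},\ell_0\}.
\]
On the band $\{s_i\leq\rho\leq s_{i+1}\}$ define
\[
\xi=\min\{1,\dist(\log\rho-a,D\Z)\}\prod_{\alpha=1}^n\min\big\{1,\,D\dist(x^\alpha/\ell_i-b_\alpha,\Z)\big\}.
\]
The first factor vanishes where two bands meet, so $\xi$ is Lipschitz. On the $i$-th band $D/\ell_i\leq\rho^{-1}+D/\ell_0$, which gives item~2.

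If $a$ and the $b_\alpha$ are chosen independently and uniformly, a given point satisfies $\xi<1$ with probability at most $2(n+1)/D$. Hence item~1 holds for some choice of these numbers.

Let the $P_j$ be the non-empty intersections of an open band $\{s_i<\rho<s_{i+1}\}$ with an open cube of the corresponding grid of side $\ell_i$. There are finitely many, their union is $\{\xi>0\}$, and they are two-sided because $\ell_i\leq\ell_0$.

Fix one such set $P$, choose a unit normal $N$ at each point of $M$ (the given one if $M$ is two-sided), and write $s=s_i$. Let $Z$ be a maximal set, with mutual $\wh d$-distances at least $1$, among the points of $T_\gamma$ within $\wh d$-distance $1$ of $P$. The closed $\wh d$-balls of radius $2$ about $Z$ cover $P\cap T^1_\gamma$, so it is enough to bound $\#Z$.

On $Z$ we have $\rho\geq s/e$, and $Z$ lies in a Euclidean ball of radius $C(D)s$. Let $\beta>0$ be small. If $\#Z$ exceeds a constant $C(D,\beta)$, then by the pigeonhole principle there are distinct $x,x'\in Z$ with
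\[
|x-x'|\leq\beta s,\qquad|N(x)-N(x')|\leq\beta\qquad\text{in }\R^n.
\]
For a small fixed $c$, the disks $B_M(x,cs)$ and $B_M(x',cs)$ are disjoint, because $\wh d(x,x')\geq1$ and $M$ is embedded. By (G) they are graphs over a common plane, with nearly equal normals at their centers. So one of them lies on the side of the other to which $N$ points. The normal geodesic from the center of the lower disk meets the upper disk within distance $C\beta s$. At that center $w\leq C\beta s$. If $C\beta<\gamma/e$, this contradicts $x,x'\in T_\gamma$. Therefore $\#Z\leq C(D,\gamma)$.
\end{proof}

\subsection{Proof of item~\ref{It0} of Theorem~\ref{main}}

Write $d=\wh d(\cdot,Y)$. Since $d\mu=(\rho V)^2d\wh A$, items~\ref{S2} and~\ref{S3} of Theorem~\ref{structure} give
\[
\mu(\{d>t\})\leq C\int_{\{d>t\}}e^{-d}\,d\wh A\leq Cm\int_t^\infty s^2e^{-s}\,ds.
\]
Hence there is $t_0=t_0(X,\Phi)\geq1$ such that
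\begin{equation}\label{half}
\mu(\{d\leq t_0\})\geq m/2.
\end{equation}

Let $R\geq e$ and $\Omega=\{d\leq Rt_0\}$. Define $\eta$ to be $1$ on $\{d\leq t_0\}$, to be $0$ outside $\Omega$, and to be $1-\log(d/t_0)/\log R$ in between. The Dirichlet integral is conformally invariant. Summing item~\ref{S3} of Theorem~\ref{structure} over dyadic values of $d$, we get
\begin{equation}\label{logcut}
\int_M|\nabla\eta|^2\leq\frac1{(\log R)^2}\int_{\{t_0\leq d\leq Rt_0\}}\frac{d\wh A}{d^2}\leq\frac{Cm}{\log R},\qquad\wh A(\Omega)\leq CR^2m.
\end{equation}
Let $\xi$ be given by Proposition~\ref{cut} for this $\Omega$ and some $D\geq2$, and put $\varphi=\eta\xi$. We estimate $Q(\varphi)$ from both sides.

\begin{claim}\label{upper}
One can choose $R$ and $D$, depending only on $X$ and $\Phi$, so that
\[
Q(\varphi)\leq-\frac\delta4\,m+C\,\Area(M).
\]
\end{claim}
\begin{proof}
The gradient of $\xi$ vanishes almost everywhere on $\{\xi=1\}$. So~\eqref{logcut} and items~1 and~2 of Proposition~\ref{cut} give
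\[
\int_M|\nabla\varphi|^2\leq\frac{Cm}{\log R}+\frac{CR^2m}D+CD^2\Area(M).
\]
Since $d\mu\leq d\wh A$, \eqref{half} gives
\[
\int_M\varphi^2\,d\mu\geq\frac m2-\frac{CR^2m}D.
\]
By~\eqref{qbounds} and $0\leq\varphi\leq1$,
\[
Q(\varphi)\leq C\int_M|\nabla\varphi|^2-\delta\int_M\varphi^2\,d\mu+C\,\Area(M).
\]
It remains to take first $R$ and then $D$ large.
\end{proof}

\begin{claim}\label{lower}
With these values of $R$ and $D$,
\[
Q(\varphi)\geq-\frac\delta8\,m-C\,\Ind(M).
\]
\end{claim}
\begin{proof}
By~\eqref{logcut} there is $\ve=\ve(X,\Phi)>0$ with $\ve\wh A(\Omega)\leq\delta m/8$. Let $\gamma\in(0,1)$ be given by item~\ref{S4} of Theorem~\ref{structure} for this $\ve$.

Let $\varphi_j$ equal $\varphi$ on $P_j$ and $0$ elsewhere. These functions are Lipschitz and pairwise $Q$-orthogonal, and $Q(\varphi)=\sum_jQ(\varphi_j)$. Each $P_j$ is two-sided, so $\varphi_j$ defines a section of the normal bundle of $M$. Therefore $Q(\varphi_j)<0$ for at most $\Ind(M)$ values of $j$. For those values, item~\ref{S4} of Theorem~\ref{structure} and item~3 of Proposition~\ref{cut} give
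\[
Q(\varphi_j)\geq-\ve\wh A(\Omega\cap P_j)-C(D,\gamma).
\]
Adding these inequalities and discarding the non-negative terms proves the claim.
\end{proof}

The two claims yield $m\leq C(\Ind(M)+\Area(M))$. Since $|A_M|^2+H^2+1\leq V^2$, this proves~\eqref{maineq}.

\subsection{Proof of items~\ref{It1} and~\ref{It2} of Theorem~\ref{main}}

By the Gauss--Bonnet theorem and~\eqref{qbounds}, the Euler characteristic of $M$ has absolute value at most $Cm$. As $m\geq c$, we obtain
\begin{equation}\label{genus}
g(M)+1\leq Cm.
\end{equation}
Item~\ref{It1} now follows from the bound on $m$.

Let $\vec H$ be the usual mean curvature vector of $M$ in $\R^n$, so that $|\vec H|\leq CV$. Simon's inequality~\cite[Section~1]{Si} states that a closed surface in $\R^n$ satisfies
\[
\Area(M\cap B)\leq Cr^2\int_M|\vec H|^2
\]
for every Euclidean ball $B$ of radius $r$. The right-hand side is at most $Cmr^2$, which gives the first assertion of item~\ref{It2}.

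White's compactness theorem~\cite{W1} states that closed embedded $\Phi$-minimal surfaces with bounded area and genus subconverge to a closed embedded $\Phi$-minimal surface, smoothly and with multiplicity outside a finite set. By item~\ref{It1}, bounds on area and index imply a bound on the genus. This gives the second assertion.

\subsection{Proof of item~\ref{It3} of Theorem~\ref{main}}

We have shown that
\[
H^2\Area(M)\leq m\leq C_1\big(\Ind(M)+\Area(M)\big)
\]
for a constant $C_1=C_1(X,\Phi)\geq1$. Let $H_0=\sqrt{2C_1}$. If $|H|\geq H_0$, then $C_1\Area(M)\leq m/2$, and so $m\leq2C_1\Ind(M)$. This gives the area estimate, and~\eqref{genus} gives the genus estimate.

Finally, Topping's inequality~\cite{To} states that the intrinsic diameter of a closed connected surface in $\R^n$ is at most a universal constant times $\int_M|\vec H|$. Hence
\[
\Diam(M)\leq C\,\big(m\,\Area(M)\big)^{1/2}\leq\frac{Cm}{|H|}\leq\frac{C\,\Ind(M)}{|H|}.
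\]
This completes the proof of Theorem~\ref{main}.

\begin{remark}
Ellipticity enters only through elliptic estimates and the positivity of $\delta$ in~\eqref{qbounds}. No pinching of $\Psi$ is needed, because the cutoff function $\varphi$ has Dirichlet energy smaller than any prescribed fraction of $m$, up to a multiple of the area. Embeddedness is used in Step~3 of Claim~\ref{peaks}, in the positivity of the gap function, and in Proposition~\ref{cut}. Evenness is what allows the comparison~\eqref{compare} between sheets of opposite orientation.
\end{remark}

\end{document}
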